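\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\br}{\langle r\rangle}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}

\begin{document}
\title{The critical $p$-Laplace equation on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for the equation $-\Delta_pu+hu^{p-1}=u^{p^*-1}$ on a closed Riemannian $n$-manifold, for all $1<p<n$, $p\ne2$: a positive solution exists if and only if the left-hand side is coercive. No condition is placed on the dimension, the curvature or the topology. In the coercive case there are infinitely many positive solutions if $p<2$ and $p^2\le n$, or if $2<p\le\frac{n+2}3$ and the scalar curvature is negative somewhere. For $2<p<\frac{n+2}3$ and positive scalar curvature, the set of all positive solutions is compact.
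\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 35J92, 35B33, 58E05, 58J05, 53C21}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, let $1<p<n$ and let $h\in C^\infty(M)$. We study positive solutions of
\begin{equation}\label{eq}
-\Delta_pu+hu^{p-1}=u^{q-1}\quad\text{in }M,\qquad q:=p^*=\frac{np}{n-p},
\end{equation}
where $\Delta_pu=\diver(|\nabla u|^{p-2}\nabla u)$. For $p=2$ and $h=\frac{n-2}{4(n-1)}\Scal$ this is the Yamabe equation. At small scales \eqref{eq} becomes
\begin{equation}\label{eq0}
-\Delta_pu=u^{q-1}\quad\text{in }\RR^n,
\end{equation}
which is solved by the translates of the Aubin--Talenti bubbles
$$
U_\lambda(y)=\lambda^{-\frac{n-p}p}U(y/\lambda),\qquad U(y)=c_{n,p}\big(1+|y|^{\frac p{p-1}}\big)^{-\frac{n-p}p}.
$$

There are no other positive solutions of \eqref{eq0}. This was proved in \cite{CGS} for $p=2$, and in \cite{DMMS,Sc,Ve} for every $p$ when the energy is finite. Catino, Monticelli and Roncoroni \cite{CMR} removed the energy hypothesis in low dimensions, and extended their method to noncompact manifolds of nonnegative curvature. After further progress by Ou \cite{Ou} and others, Zhang \cite{Zh} obtained the full classification. He, Sun and Wang \cite{HSW} then proved the corresponding rigidity under $\mathrm{Ric}\ge0$. These theorems identify the way in which \eqref{eq} can lose compactness. As in the Yamabe problem, the next task is to deduce existence and a priori estimates.

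There is one evident obstruction. If \eqref{eq} has a positive solution $u$, Picone's inequality gives
$$
E(\phi):=\int_M|\nabla\phi|^p+h|\phi|^p\ \ge\ \int_Mu^{q-p}|\phi|^p .
$$
Hence $E$ is \emph{coercive}: $E(\phi)\ge c\|\phi\|_{W^{1,p}}^p$ for some $c>0$. This leads to the question:

\medskip
{\em Does \eqref{eq} have a positive solution whenever $E$ is coercive?}
\medskip

For $p=2$ the question contains the positive case of the Yamabe problem \cite{Au,Sch}. It was raised and partly answered by Bahri and Brezis \cite{BB}, and it has recently been settled by Chen and Ma \cite{CM}. For $p\neq2$ the equation was studied by Druet \cite{Dr00}. When $n$ is large in terms of $p$, he found a minimizer of $E(u)/\|u\|_q^p$ if $p<2$ and $h$ is negative somewhere, or if $p>2$ and $\Scal$ is positive somewhere. Minimization cannot give a general answer. For example, if $p<2$ and $h$ is large, the optimal Sobolev inequality of \cite{AL,Dr99} shows that there is no minimizer.

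Our main result answers the question for every $p\ne2$.

\begin{theorem}\label{t1}
Let $1<p<n$, $p\ne2$. Equation \eqref{eq} has a positive solution $u\in C^1(M)$ if and only if $E$ is coercive.
\end{theorem}

In a large range of exponents we obtain much more, without any symmetry or nondegeneracy assumption.

\begin{theorem}\label{t2}
Let $E$ be coercive and assume that
\begin{itemize}
\item[(i)] $1<p<2$ and $p^2\le n$, or
\item[(ii)] $2<p\le\frac{n+2}3$ and $\Scal<0$ at some point.
\end{itemize}
Then \eqref{eq} has infinitely many positive solutions, with pairwise distinct energies.
\end{theorem}

\begin{corollary}
If $n\ge4$ and $1<p<2$, then \eqref{eq} has either no positive solution or infinitely many.
\end{corollary}

This alternative is false for $p=2$: on the round sphere, with $h$ a small positive constant, the positive solution is unique \cite{BV}.

Positive scalar curvature gives instead a priori estimates, whatever the potential. Since no energy bound is assumed, the proof needs the classification for \eqref{eq0} without the energy hypothesis.

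\begin{theorem}\label{t3}
Let $2<p<\frac{n+2}3$ and $\Scal>0$ on $M$. Then the set of positive solutions of \eqref{eq} is compact in $C^1(M)$.
\end{theorem}

We do not decide whether the solutions in Theorem \ref{t2} are unbounded.

We now describe the proof of Theorem \ref{t1}. Two separated bubbles of scale $\lambda$ interact at order $\lambda^a$, where $a=\frac{n-p}{p-1}$. We compare this with the amount $e(x,\lambda)$ by which the energy of a suitably corrected bubble at $x\in M$ exceeds its Euclidean value. There are three cases.
\begin{itemize}
\item If $e$ has a leading term larger than $\lambda^a$ which is negative somewhere, the mountain pass theorem applies.
\item If $|e|\le C\lambda^a|\log\lambda|$ everywhere, interactions dominate and we use the topological induction of Bahri and Coron \cite{BC}. As in \cite{BB}, the number of bubbles is tied to their scale.
\item If $e\gg\lambda^a$ on an open set, we sweep $M$ by chains of bubbles. Every deformation of this family must cross an energy barrier located over that set.
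\end{itemize}
Thus we never need to know the sign of the coefficients of $e$, and no positive mass theorem is required.

Several ingredients have earlier models. Corrected bubbles are used for the Yamabe equation in \cite{Br}, and solutions made of a chain of bubbles were constructed under symmetry, for $p=2$, in \cite{CWY}. The configurations defining our barrier come from the Borsuk--Ulam argument in Gromov's waist theorem \cite{Gr}; see also \cite{Gu}. The lower bound on the barrier adapts to several bubbles the treatment of the second variation by Figalli and Zhang \cite{FZ}. The proof of Theorem \ref{t3} follows Schoen's blow-up scheme as in \cite{LZ,Dr04}; a Pohozaev argument on necks for the Euclidean $p$-Laplacian appears in \cite{QZ}.

Section \ref{s2} recalls known facts and constructs the corrected bubbles. Section \ref{s3} contains the two energy estimates. Sections \ref{s4} and \ref{s5} treat the second and third cases above, and Section \ref{s5} ends with the proofs of Theorems \ref{t1} and \ref{t2}. Theorem \ref{t3} is proved in Appendix \ref{app}.

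\section{Preliminaries}\label{s2}

Throughout, $p\ne2$ and $E$ is coercive. We write $r=|y|$ for $y\in\RR^n$, and
$$
p'=\frac p{p-1},\qquad\gamma=\frac{n-p}p,\qquad a=\frac{n-p}{p-1},\qquad\sigma=\int_{\RR^n}U^q,\qquad\beta=\frac\sigma n .
$$
Then $a=\gamma+\frac ap$, $(a+1)p=n+a$, and
$$
U\asymp(1+r)^{-a},\qquad|U'|^{p-1}\asymp r(1+r)^{-n}.
$$
Note that $a\ge p$ means $n\ge p^2$, that $a\ge2$ means $p\le\frac{n+2}3$, and that $a<n$ if $p>2$. On $X=W^{1,p}(M)$, with norm $\|\cdot\|$, we consider
$$
I(u)=\frac1pE(u)-\frac1q\int_Mu_+^q .
$$
Its nonzero critical points are positive $C^1$ solutions of \eqref{eq}, see \cite{Dr00}. The Euclidean energy of a bubble is $\beta$.

\subsection{Two known facts}
The first is Struwe's theorem for the $p$-Laplacian \cite{Sa,MW}, combined with the classification of finite energy solutions.

\begin{lemma}\label{l-ps}
If $I(u_\nu)\to c$ and $I'(u_\nu)\to0$, there are a critical point $u\ge0$, an integer $j\geq0$ and points $x_1,\dots,x_j\in M$, not necessarily distinct, such that along a subsequence
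$$
(u_\nu)_+^q\,dv\rightharpoonup u^q\,dv+\sigma\sum_{i=1}^j\delta_{x_i},\qquad c=I(u)+j\beta .
$$
\end{lemma}

\begin{proof}
We recall the argument. By coercivity $u_\nu$ is bounded and $(u_\nu)_-\to0$. The gradients converge almost everywhere \cite{BM}, so the weak limit $u$ is a critical point. By \cite{Li} the limit measure is $u^qdv$ plus atoms. By the profile decomposition \cite{So}, applied in normal coordinates, the mass of an atom is the sum of the integrals $\int w^q$ over certain nonzero weak limits $w$ of rescalings of $u_\nu$. Again by \cite{BM}, each $w$ is a nonnegative finite energy solution of \eqref{eq0}. Hence it is a bubble \cite{DMMS,Sc,Ve}. Finally, $I(u_\nu)=\frac1n\int(u_\nu)_+^q+o(1)$.
\end{proof}

The second concerns the linearized operator and its quadratic form,
\begin{align*}
L\varphi&=-\diver\big(|U'|^{p-2}(\nabla\varphi+(p-2)\varphi_r\,y/r)\big)-(q-1)U^{q-2}\varphi,\\
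Q(\varphi)&=\int|U'|^{p-2}\big(|\nabla\varphi|^2+(p-2)\varphi_r^2\big)-(q-1)U^{q-2}\varphi^2 .
\end{align*}
Let $\mathcal H$ be the space of $\varphi\in W^{1,2}_{\rm loc}(\RR^n\setminus\{0\})$ with
$$
\int|U'|^{p-2}|\nabla\varphi|^2+\int_{r>1}|U'|^{p-2}r^{-2}\varphi^2<\infty .
$$
Compactly supported functions which are constant near $0$ are dense in $\mathcal H$, by cutting off and using Poincar\'e's inequality on small annuli. Put $Z_0=\gamma U+y\cdot\nabla U$ and $Z_j=\partial_jU$ for $1\le j\le n$.

\begin{lemma}[\cite{FZ,PV}]\label{l-nd}
The kernel of $L$ in $\mathcal H$ is spanned by $Z_0,\dots,Z_n$. If $\varphi\in\mathcal H$ and $\int U^{q-1}\varphi=0$, then $Q(\varphi)\ge0$, with equality only if $\varphi$ lies in this kernel.
\end{lemma}

We fix $\zeta_0,\dots,\zeta_n\in C_c^\infty(\RR^n\setminus\{0\})$, with $\zeta_0$ radial and $\zeta_j=\zeta(r)y_j$ for $j\ge1$, such that
$$
\int\zeta_iZ_j=\delta_{ij},\qquad\int\zeta_iU=0 .
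$$

\subsection{Corrected bubbles}
Let $\br=r+1/r$. Denote by $\mathcal S_\alpha$ and $\mathcal T_\alpha$ the spaces of smooth functions on $\RR^n\setminus\{0\}$ which satisfy, respectively,
$$
r^j|\nabla^j\varphi|\le C_j\,r|U'|\br^\alpha,\qquad r^j|\nabla^jf|\le C_j(1+r)^{-n}\br^\alpha\qquad\text{for all }j\ge0 .
$$

\begin{lemma}\label{l-lin}
Let $p>2$ and $2\le\alpha<a$. For every $f\in\mathcal T_\alpha$ there are unique $\varphi\in\mathcal S_\alpha$ and $\nu_j\in\RR$ with $L\varphi=f+\sum\nu_j\zeta_j$ and $\int\zeta_j\varphi=0$ for all $j$. They depend continuously on $f$.
\end{lemma}

\begin{proof}
In the variable $\log r$, the operator $r^2|U'|^{2-p}L$ is uniformly elliptic on $\RR\times S^{n-1}$, and its coefficients converge exponentially at both ends. The indicial equations for $r^s$ are
$$
(p-1)s(s+n-p')=\mu\quad\text{at }0,\qquad(p-1)s(s+a)=\mu\quad\text{at }\infty,
$$
where $\mu\ge0$ runs over the spectrum of $S^{n-1}$. So there are no roots in $(p'-n,0)$ at $0$, and none in $(-a,0)$ at $\infty$. The growth rates of $\mathcal S_\alpha$ are $p'-\alpha$ and $\alpha-a$. They lie in these gaps because $p'<2\le\alpha<a<n$.

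By \cite{LM,MP}, $L$ is Fredholm between the corresponding weighted H\"older spaces, and its kernel is the same for all rates in the gaps. Its range is the annihilator of the kernel of the adjoint with the dual rates. Here $L$ is symmetric, and duality reflects each gap onto itself. Elements of the kernel are $O(r^{-\delta})$ at $0$ and $O(r^{\delta-a})$ at $\infty$ for all $\delta>0$, so they belong to $\mathcal H$. By Lemma \ref{l-nd}, both kernel and cokernel are given by the $Z_j$. Take $\nu_j=-\int fZ_j$. Higher derivatives are bounded by interior estimates on the cylinder.
\end{proof}

Given $x\in M$, an orthonormal frame at $x$ and $\lambda>0$, we put $\hat u(y)=\lambda^\gamma u(\exp_x\lambda y)$. Let $g_\lambda$ be the metric with coefficients $g_{ij}(\lambda y)$ in normal coordinates. Equation \eqref{eq} becomes $\mathcal F(\hat u)=0$, where
$$
\mathcal F(w)=\sqrt{\det g_\lambda}\,\big(-\Delta_{p,g_\lambda}w+\lambda^ph(\exp_x\lambda y)w^{p-1}-w^{q-1}\big).
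$$
We shall use the following exponents and weights:
$$
\begin{array}{c|ccccc}
&a_0&a_1&b&\ell&\omega\\ \hline
p>2&a&a&|U'|&r&\min\{1,\lambda\br\}^{a}\\
p<2&\min\{a,p\}&\min\{a,2\}&(1+r)^{-a-1}&1+r&(\lambda\ell)^{a_0}
\end{array}
$$
Set $\eps(\lambda)=\lambda^{a_0}|\log\lambda|$. In both cases $b^{p-1}/\ell\asymp(1+r)^{-n}$, and direct integration gives
\begin{equation}\label{om}
\int_{r<1/\lambda}\omega(1+r)^{-n-a}\le C\eps(\lambda),\qquad\int_{r<1/\lambda}\omega^2b^p\le C\lambda^{a_1}.
\end{equation}

In the next lemma all estimates are uniform in $x$, and constants may depend on $\rho$.

\begin{lemma}\label{l-W}
There is $\rho_0>0$ with the following property. For $0<\rho\le\rho_0$ and small $\lambda$ there are Lipschitz functions $W=W_{x,\lambda}\ge0$, supported in $\overline{B_\rho(x)}$ and depending continuously on $(x,\lambda)$ in $X$, such that the following hold.
\begin{itemize}
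\item[(i)] $\hat W\le CU$ and $|\nabla\hat W|\asymp|U'|$ for $r<\rho/\lambda$, and $\hat W\ge cU$ for $r\le\rho/(2\lambda)$. As $\lambda\to0$, $\hat W\to U$ uniformly, in $C^1_{\rm loc}(\RR^n\setminus\{0\})$ and in $\mathcal D^{1,p}(\RR^n)$.
\item[(ii)] For $r<\rho/\lambda$ we have $\mathcal F(\hat W)=\sum\nu_j\zeta_j+R$, where $\nu_j=o(1)$ and $|R|\le C\omega(1+r)^{-n}$. Moreover $\int\zeta_j\hat W=O(\lambda^a)$.
\end{itemize}
The excess $e(x,\lambda):=I(W_{x,\lambda})-\beta$ has the following expansions.
\begin{itemize}
\item[(iii)] If $p>2$, let $A=\{i+jp:i,j\in\mathbb N_0\}\cap[2,a)$. There are continuous functions $c_\alpha$ on $M$, independent of $\rho$, such that
$$
e(x,\lambda)=\sum_{\alpha\in A}c_\alpha(x)\lambda^\alpha+O(\lambda^a|\log\lambda|).
$$
If $a>2$, then $c_2=-c\,\Scal$. If $a=2$, then $e=-c\,\Scal(x)\lambda^2|\log\lambda|+O(\lambda^2)$. In both formulas $c>0$.
\item[(iv)] If $p<2$, then $e=\frac1p\int hW^p+O(\lambda^a+\lambda^2|\log\lambda|)$.
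\end{itemize}
\end{lemma}

\begin{proof}
If $p<2$, put $A=\emptyset$. If $p>2$, we first construct functions $\varphi_\alpha\in\mathcal S_\alpha$ for $\alpha\in A$. By homogeneity, $(1+r)^n\mathcal F(U+\varphi)$ is a smooth function of the quantities
\begin{equation}\label{small}
\lambda\br,\qquad(\lambda\br)^p,\qquad\frac{\varphi}{r|U'|},\qquad\frac{\nabla\varphi}{|U'|},\qquad\frac{r\nabla^2\varphi}{|U'|},
\end{equation}
as long as these are small. All its derivatives in these quantities and in $(\log r,y/r)$ are bounded uniformly in $y$. It vanishes when the quantities vanish. It has no term linear in $\lambda\br$, because the coordinates are normal.

Insert $\varphi=\sum_A\lambda^\alpha\varphi_\alpha$ and apply Taylor's formula. Where $\lambda\br$ is small,
\begin{equation}\label{tay}
\mathcal F(U+\varphi)=\sum_{\alpha\in A}\lambda^\alpha(L\varphi_\alpha-f_\alpha)+O\big((\lambda\br)^a(1+r)^{-n}\big).
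\end{equation}
Here $f_\alpha\in\mathcal T_\alpha$ depends only on the jets of $g,h$ at $x$ and on the $\varphi_{\alpha'}$ with $\alpha'<\alpha$. We determine the $\varphi_\alpha$ successively by Lemma \ref{l-lin}. By uniqueness, they define functions on $T_xM$ which do not depend on the frame and are continuous in $x$.

Let $\chi$ be a cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For both ranges of $p$ define
$$
\hat W=\big(U-U(\rho/\lambda)\big)_++\chi(\lambda\br/\rho)\sum_{\alpha\in A}\lambda^\alpha\varphi_\alpha .
$$
For $j\le2$, the $j$-th derivatives of the second summand are at most $C(\lambda\br)^2r^{1-j}|U'|$, with $C$ independent of $\rho$. On its support $\lambda\br\le\rho$. This gives (i) if $\rho_0$ is small.

Subtracting $U(\rho/\lambda)\le C\lambda^a(1+r)^aU$ affects only the terms of order zero, and by at most $C\omega(1+r)^{-n}$. For $p>2$, (ii) then follows from \eqref{tay} where $\lambda\br\le\rho/4$. Elsewhere $\omega\asymp1$ and $|\mathcal F(\hat W)|\le C(1+r)^{-n}$. For $p<2$ the function $W$ is radial, and the remaining errors are $O(\lambda^2r|U'|^{p-1}+\lambda^pU^{p-1})$. This proves (ii).

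For (iii), the energy density divided by $(1+r)^{-n-a}$ is again a smooth function of \eqref{small} with bounded derivatives. Its term of order $\lambda^\alpha$ is $O((\lambda\br)^\alpha(1+r)^{-n-a})$, which is integrable on $\RR^n$ because $\alpha<a<n$. Its integral defines $c_\alpha\lambda^\alpha$. The remainder, including the effect of $U(\rho/\lambda)$, is bounded by \eqref{om}. The region $\lambda\br\ge\rho/4$ contributes $O(\lambda^a)$ to all integrals.

If $a>2$, the term linear in $\varphi_2$ integrates to zero by \eqref{eq0}. The spherical mean of $\sqrt{\det g_\lambda}$ is $1-\frac{\Scal(x)}{6n}\lambda^2r^2+O(\lambda^3r^3)$. Hence $c_2=-\frac{\kappa}{6n}\Scal$, where
\begin{equation}\label{kap}
\kappa:=\int r^2\Big(\frac{|U'|^p}p-\frac{U^q}q\Big)=\frac3{n+2}\int r^2|U'|^p>0 .
\end{equation}
The equality follows by testing \eqref{eq0} with $r^3U'$. If $a=2$ or $p<2$, then $W$ is radial. The same expansion of the volume, together with $|U'|^p\sim c\,r^{-n-a}$ at infinity, gives the last formula in (iii) and also (iv).
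\end{proof}

Testing (ii) with $\hat W$ and using \eqref{om} gives $E(W)=\int W^q+O(\eps(\lambda))$. Therefore
\begin{equation}\label{neh}
\frac1n\int W^q=\beta+e+O(\eps(\lambda)),\qquad\max_{t\ge0}I(tW)=\beta+e+O(\eps(\lambda)).
\end{equation}

\section{Energy estimates for several bubbles}\label{s3}

\subsection{The upper bound}
We superpose bubbles by taking their maximum, because this preserves subsolutions. Let $H(t)=t^p/p-t^q/q$. It has a strict maximum $H(1)=\frac1n$ and a single positive zero $T_0>1$. Put $T=2T_0$ and $\rho=\rho_0$. For $\bx=\{(x_i,t_i)\}_{i=1}^k$, with $x_i\in M$ and $0\le t_i\le T$, define
$$
v=f_\lambda(\bx):=\max_it_iW_i,\qquad W_i=W_{x_i,\lambda}.
$$
This is a continuous function of $(\lambda,\bx)$ with values in $X$. Let $\Omega_i$ be the set on which $i$ is the first index attaining the maximum, and let $m_i=\int_{\Omega_i}W_i^q\le\sigma+o(1)$. For a large constant $C_0$ set
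$$
\eta(\lambda)=\max_xe(x,\lambda)_++C_0\eps(\lambda).
$$

\begin{proposition}\label{p-up}
For small $\lambda$ the following hold. The constants and the terms $o(1)$, as $\lambda\to0$, are uniform in $k$ and $\bx$.
\begin{itemize}
\item[(a)] For every set $J$ of at most two indices, possibly empty,
$$
I(v)\le(k-|J|)\beta+k\eta(\lambda)+\sum_{i\in J}\big(H(t_i)m_i+o(1)\big).
$$
\item[(b)] Fix $L_0>0$. There is $c>0$ such that $I(v)\le k\beta+k\eta(\lambda)-c$ if some $t_i\notin[\frac12,T_0]$, or some $m_i\le\sigma/2$, or $d(x_i,x_j)\le L_0\lambda$ for some $i\ne j$.
\item[(c)] If $t_i\ge\frac12$ and $m_i\ge\sigma/2$ for all $i$, and $k_0\le k\le\lambda^{-n}$ for a suitable constant $k_0$, then
$$
I(v)\le k\beta+k\eta(\lambda)-c\,k^{1+a/n}\lambda^a .
$$
\end{itemize}
\end{proposition}

\begin{proof}
We use Kato's inequality: if $v_i$ are Lipschitz and $-\Delta_pv_i\le F_i\in L^\infty$ weakly, then $-\Delta_p\max v_i\le\sum F_i\mathbf 1_{\Omega_i}$. For two functions, let $\psi\ge0$ and $\theta=\min\{1,(v_2-v_1)_+/\delta\}$. Test the two inequalities with $(1-\theta)\psi$ and $\theta\psi$, and add. The term containing $\nabla\theta$ is nonnegative by monotonicity, so we can drop it and let $\delta\to0$. The general case follows by induction.

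The outer normal derivative of $W_i$ on $\partial B_\rho(x_i)$ is negative. Hence Lemma \ref{l-W}(ii) gives, weakly on $M$,
$$
-\Delta_pW_i+hW_i^{p-1}\le K_iW_i^{q-1}+R_i .
$$
Here $K_i\to1$ uniformly, $\int(K_i-1)W_i^q=O(\lambda^a)$, $R_i\ge0$ and $\int R_iW_i\le C\eps(\lambda)$. Apply Kato's inequality and test with $(v-m)_+=v-\min\{v,m\}$, where $m\ge0$. We get
\begin{equation}\label{up}
I(v)\le\sum_iI_i+Ck\eps(\lambda)+\frac1pD_m,\qquad I_i=\int_{\Omega_i}\Big(\frac{t_i^p}pK_i-\frac{t_i^q}q\Big)W_i^q,
\end{equation}
where $D_0=0$ and in general
$$
D_m=\int_{\{v<m\}}|\nabla v|^p+Cm\int v^{p-1}-\frac12\sum_it_i^{p-1}\int_{\Omega_i}W_i^{q-1}\min\{v,m\}.
$$

Clearly $I_i=H(t_i)m_i+o(1)$. Also $I_i\le\beta+e(x_i,\lambda)_++C\eps(\lambda)$. This is immediate if $H(t_i)\le\frac1{2n}$. Otherwise the integrand is nonnegative, so we can replace $\Omega_i$ by $M$ and use \eqref{neh}. Taking $m=0$ proves (a).

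If $d(x_i,x_j)\le L_0\lambda$, then
$$
m_i+m_j\le\int W_i^q+W_j^q-\min\{W_i,W_j\}^q\le2\sigma-c .
$$
Thus all the cases of (b) follow from (a).

For (c), take $m=\lambda^{a/p}s^{-a}$ with $\lambda\le s\le1$, and write $d_i=d(x_i,\cdot)$. On $\Omega_i\cap\{v<m\}$ we have $\lambda+d_i\ge cs$ by Lemma \ref{l-W}(i), so $|\nabla v|\le Cm/s$. Next,
$$
\int v^{p-1}\le C\lambda^\gamma\sum_i\int_{\Omega_i}d_i^{p-n}\le C\lambda^\gamma\sum_i|\Omega_i|^{p/n}\le C\lambda^\gamma k^{1-p/n}.
$$
Finally $v\le C\lambda^{-\gamma}$ and $m\le\lambda^{-\gamma}$, so $\min\{v,m\}\ge c\,m\lambda^\gamma v$. Since $m\lambda^\gamma=(\lambda/s)^a$, these three estimates give
$$
D_m\le(\lambda/s)^a\big(Cs^{-n}+Ck^{1-p/n}-ck\big).
$$
Choose $s$ to be a large constant times $k^{-1/n}$.
\end{proof}

\subsection{The lower bound}
The next estimate takes the place of a finite-dimensional reduction.

\begin{proposition}\label{p-low}
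Fix $k$ and $\rho\le\rho_0$. There are $c,C,\delta_0>0$ with the following property. Let $z_1,\dots,z_k\in M$ have mutual distances at least $3\rho$. Let $W_i=W_{z_i,\lambda_i}$ with $\lambda:=\max\lambda_i\le\delta_0$, and let $V=\sum W_i$. Suppose that $\|\phi\|\le\delta_0$ and
\begin{equation}\label{orth}
\int_MW_i^{q-1}\phi=0,\qquad\int_{\RR^n}\zeta_j\hat\phi_i=0\qquad(1\le i\le k,\ 0\le j\le n),
\end{equation}
where $\hat\phi_i$ is the rescaling of $\phi$ at $(z_i,\lambda_i)$. Then
$$
I(V+\phi)\ge k\beta+\sum_ie(z_i,\lambda_i)+c\|\phi\|^{\max\{2,p\}}-C\lambda^{a_1}.
$$
\end{proposition}

\begin{proof}
Let $\mathcal B(\xi,\xi')=\frac1p|\xi+\xi'|^p-\frac1p|\xi|^p-|\xi|^{p-2}\xi\cdot\xi'$. It is well known that $\mathcal B(\xi,\xi')\asymp\Phi(|\xi|,|\xi'|)$, where $\Phi(s,t)=(s+t)^{p-2}t^2$. We have
\begin{equation}\label{el1}
\Phi(s,t)\le C(s^p+t^p),\qquad t^p\le C(\Phi(s,t)+s^p).
\end{equation}
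Since $\Phi(s,t)/t$ increases with $t$, we also have, for $\delta>0$ and $0\le\omega\le1$,
\begin{equation}\label{el2}
t'\,\partial_t\Phi(s,t)\le\delta\Phi(s,t)+C_\delta\Phi(s,t'),\qquad\omega s^{p-1}t\le\delta\Phi(s,t)+C_\delta\omega^2s^p .
\end{equation}
Put
$$
N^2=\int_M\mathcal B(\nabla V,\nabla\phi)+\mathcal B(V,\phi),\qquad N_*^2=N^2+\lambda^{a_1}.
$$
By H\"older's inequality, $c\|\phi\|^{\max\{2,p\}}\le N^2\le C\|\phi\|^{\min\{2,p\}}$. The $W_i$ have disjoint supports, so it suffices to prove
\begin{equation}\label{goal}
I(V+\phi)-I(V)\ge cN^2-C\lambda^{a_1}.
\end{equation}
The left-hand side equals
\begin{equation}\label{exp}
I'(V)\phi+\int\mathcal B(\nabla V,\nabla\phi)+\int h\,\mathcal B(V,\phi)-\int\mathcal R,
\end{equation}
where $\mathcal R=\frac1q(V+\phi)_+^q-\frac1qV^q-V^{q-1}\phi$.

Write $d_i=d(z_i,\cdot)$. Where $\min_id_i\ge\rho/2$ we have $V^p+|\nabla V|^p\le C\lambda^a$. By \eqref{el1} and the trace inequality,
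\begin{equation}\label{tr}
\int_{\partial B_\rho(z_i)}|\phi|^p\le CN_*^2 .
\end{equation}

\smallskip
\noindent\emph{Step 1: a Hardy inequality.} We claim that
\begin{equation}\label{hardy}
\int_{r<\rho/\lambda_i}\Phi(b,|\hat\phi_i|/\ell)\,dy\le CN_*^2 .
\end{equation}
By density we may take $\phi$ smooth here. Let $t=|\hat\phi_i|/\ell$ and $\tau=t\,\partial_t\Phi/\Phi$, so that $\tau$ lies between $p$ and $2$. As $\Phi$ is homogeneous of degree $p$,
$$
\diver\big(\Phi(b,t)\,y\big)=\Big(n-\tau\frac{r\ell'}\ell+(p-\tau)\frac{rb'}b\Big)\Phi+\frac r\ell\,\partial_t\Phi\;\partial_r|\hat\phi_i| .
$$
The bracket is affine in $\tau$. It is at least $n-p$ for $\tau=p$, and at least $\min\{a,n\}$ for $\tau=2$. To check the latter, use $2+(p-2)(a+1)=n-a$, together with $rb'/b\ge-(a+1)$ if $p>2$ and $rb'/b=-(a+1)r/\ell$ if $p<2$.

Integrate, and absorb the last term by \eqref{el2}. Note that $\Phi(b,\cdot)\le C\Phi(|\nabla\hat W_i|,\cdot)$. The boundary term is at most $CN_*^2$ by \eqref{el1} and \eqref{tr}. This proves \eqref{hardy}.

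For $r\le\rho/(2\lambda_i)$ we have $(1+r)^{-p}\Phi(\hat W_i,|\hat\phi_i|)\le C\Phi(b,t)$. Therefore
\begin{equation}\label{hardy2}
\int_{B_\rho(z_i)}(\lambda_i+d_i)^{-p}\,\Phi(V,|\phi|)\le CN_*^2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: the first and last terms of \eqref{exp}.} By \eqref{orth}, the multipliers in Lemma \ref{l-W}(ii) do not contribute to $I'(V)\phi$. Hence
$$
|I'(V)\phi|\le C\sum_i\Big(\int_{r<\rho/\lambda_i}\omega\,b^{p-1}\frac{|\hat\phi_i|}\ell+\lambda_i^\gamma\int_{\partial B_\rho(z_i)}|\phi|\Big),
$$
where $\omega$ is taken at scale $\lambda_i$. By \eqref{om}, \eqref{el2}, \eqref{tr} and \eqref{hardy},
\begin{equation}\label{lin}
|I'(V)\phi|\le\delta N^2+C_\delta\lambda^{a_1}\qquad\text{for every }\delta>0 .
\end{equation}

On $\{|\phi|>V\}\cap\{d_i\le\rho/2\}$ we have $t\ge cb$, so $b^p\le C\Phi(b,t)$. Thus $\int_{\{|\phi|>V\}}|\nabla V|^p\le CN_*^2$, and \eqref{el1} gives $\|(|\phi|-V)_+\|^p\le CN_*^2$. By Sobolev's inequality,
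\begin{equation}\label{big}
\int_{\{|\phi|>2V\}}\big(|\mathcal R|+|\phi|^q\big)\le CN_*^{2q/p}.
\end{equation}
On $\{|\phi|\le2V\}\cap B_\rho(z_i)$ we have
\begin{equation}\label{sm}
|\mathcal R|\le CV^{q-2}\phi^2\le C\Big(\frac{\lambda_i}{\lambda_i+d_i}\Big)^{p'}(\lambda_i+d_i)^{-p}\,\Phi(V,|\phi|).
\end{equation}
In particular \eqref{exp} is $O(N_*^2)$.

\smallskip
\noindent\emph{Step 3: passage to the limit.} Suppose that \eqref{goal} fails for every choice of constants. Since \eqref{exp} is $O(N_*^2)$, there is a sequence along which the $z_i$ converge and
\begin{equation}\label{contra}
\lambda\to0,\qquad N\to0,\qquad\lambda^{a_1}=o(N^2),\qquad\limsup\frac{I(V+\phi)-I(V)}{N^2}\le0 .
\end{equation}
We pass to subsequences freely. By \eqref{lin}, $I'(V)\phi=o(N^2)$.

Consider first the region $M_s=\{\min_id_i>s\}$, with $s>0$ fixed. There $V/N^{2/p}\to0$ in $W^{1,\infty}$. By \eqref{el1}, $\phi/N^{2/p}$ converges weakly in $W^{1,p}$ to some $\psi$, with a bound independent of $s$. So $\psi\in X$, and
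$$
\liminf N^{-2}\int_{M_s}\mathcal B(\nabla V,\nabla\phi)\ge\frac1p\int_{M_s}|\nabla\psi|^p .
$$
By \eqref{hardy2}, the integral of $\mathcal B(V,\phi)$ outside $M_s$ is at most $C(s+\lambda)^pN^2$. Rellich's theorem now shows that
\begin{equation}\label{lim0}
N^{-2}\mathcal B(V,\phi)\to\tfrac1p|\psi|^p\quad\text{in }L^1(M).
\end{equation}

Consider next the $i$-th bubble. The functions $\hat\phi_i/N$ are bounded in $W^{1,\min\{2,p\}}_{\rm loc}(\RR^n\setminus\{0\})$. Let $\psi_i$ be their weak and almost everywhere limit. On a fixed annulus $\mathcal A$, the set where $|\nabla\hat\phi_i|>N^{1/2}$ has measure tending to zero. Off this set, $\mathcal B$ is $1+o(1)$ times its quadratic Taylor term. Weak lower semicontinuity gives
$$
\liminf N^{-2}\int_{\mathcal A}\mathcal B(\nabla\hat W_i,\nabla\hat\phi_i)\ge\frac12\int_{\mathcal A}|U'|^{p-2}\big(|\nabla\psi_i|^2+(p-2)(\partial_r\psi_i)^2\big).
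$$
Together with \eqref{hardy} and Fatou's lemma, this shows that $\psi_i\in\mathcal H$.

We claim that the functions $N^{-2}\hat W_i^{q-2}\hat\phi_i^2\,\mathbf 1_{\{|\phi|\le2V\}}$, extended by zero for $r\ge\rho/\lambda_i$, are tight and uniformly integrable. Tightness follows from \eqref{hardy2} and \eqref{sm}. If $p>2$, then $\hat\phi_i/N$ is bounded in $W^{1,2}$ on annuli, and \eqref{hardy} bounds $N^{-2}\int_{r<1}r^{-p'}\hat\phi_i^2$. If $p<2$, then by \eqref{el2} the function $N^{-2}\Phi(1,|\hat\phi_i|)$ is bounded in $W^{1,1}$, hence in $L^{n/(n-1)}$, on every ball. This proves the claim in both cases. By Vitali's theorem and \eqref{big},
$$
N^{-2}\int\mathcal R\to\frac{q-1}2\sum_i\int U^{q-2}\psi_i^2 .
$$
For the same reasons \eqref{orth} passes to the limit, so $\int U^{q-1}\psi_i=\int\zeta_j\psi_i=0$.

If $\psi$ and all the $\psi_i$ vanish, then \eqref{exp} divided by $N^2$ tends to $1$, by \eqref{lim0} and the definition of $N$. Otherwise its lower limit is at least
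$$
\frac1pE(\psi)+\frac12\sum_iQ(\psi_i),
$$
which is positive by coercivity and Lemma \ref{l-nd}. Both cases contradict \eqref{contra}.
\end{proof}

\section{Existence with small energy excess}\label{s4}

\begin{proposition}\label{p-bc}
If $\eta(\lambda)=O(\lambda^a|\log\lambda|)$, then \eqref{eq} has a positive solution.
\end{proposition}

We give the argument of \cite{BC} in cohomological form. All coefficients are $\mathbb Z_2$.

\subsection{The parameter spaces}
Let $Y$ be the cone obtained from $M\times[0,T]$ by collapsing $M\times\{0\}$, and let $Y_j$ be its $j$-th symmetric product. Adding the vertex embeds $Y_{j-1}$ in $Y_j$, and $f_\lambda$ is a continuous map $Y_j\to X$ compatible with these inclusions. Let $D_j\subset Y_j$ be the set where some $t_i=T$. We take $Y_0$ to be a point, mapped to $0$, and $Y_{-1}=D_0=\emptyset$. The set $P_j=Y_j\setminus(Y_{j-1}\cup D_j)$ is the $j$-th symmetric product of $M\times(0,T)$, and $H^*_c(P_j)=H^*(Y_j,Y_{j-1}\cup D_j)$. The triple
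\begin{equation}\label{triple}
(Y_j,\ Y_{j-1}\cup D_j,\ Y_{j-2}\cup D_j)
\end{equation}
gives a coboundary map $\partial:H_c^*(P_{j-1})\to H_c^{*+1}(P_j)$.

The set $\mathcal M_j=\{\sum_{i=1}^j\delta_{x_i}\}\subset\mathrm{Lip}(M)^*$ is the $j$-th symmetric product of $M$. Let $\varpi:P_j\to\mathcal M_j$ be the projection. Represent the generator $\xi$ of $H^n(M)$ by a map into a topological abelian group of type $K(\mathbb Z_2,n)$, and add its values at the $x_i$. This gives a class $\xi_j\in H^n(\mathcal M_j)$ whose pullback to $M^j$ is $\sum_i\mathrm{pr}_i^*\xi$. Define
$$
\vartheta_0=1\in H_c^0(P_0),\qquad\vartheta_j=\varpi^*\xi_j\smile\partial\vartheta_{j-1}\in H_c^{j(n+1)}(P_j).
$$

\begin{lemma}\label{l-top}
$\vartheta_j\ne0$ for every $j$.
\end{lemma}

\begin{proof}
Let $J_i=(\frac T{i+1},\frac Ti)$, and let $\tau_i$ generate $H^1_c(J_i)$. The manifold $G_j=\prod_{i\le j}(M\times J_i)$ is an open subset of $P_j$. We claim that $\vartheta_j$ is the extension by zero of its top class $o_j=\prod_{i\le j}(\xi\times\tau_i)$.

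Assume this for $j-1$. The product of $G_{j-1}$ with the open cone $\{t<T/j\}$ is an open subset of $P_j\cup P_{j-1}$, and it meets $P_{j-1}$ in $G_{j-1}$. By naturality, $\partial\vartheta_{j-1}$ is the extension by zero of $o_{j-1}\times(1\times\tau_j)$. Multiplying by $\sum\mathrm{pr}_i^*\xi$ and using $\xi^2=0$ proves the claim.

Configurations with a repeated point form a closed subset of $P_j$ of codimension at least $2$, whose complement is a manifold. Removing them does not change $H_c^{j(n+1)}$, so the extension of $o_j$ is nonzero.
\end{proof}

\subsection{Proof of Proposition \ref{p-bc}}
Suppose that there is no positive solution. Put $X_j=\{I<(j+1)\beta\}$ and $\mu(u)=\sigma^{-1}u_+^qdv\in\mathrm{Lip}(M)^*$. By Lemma \ref{l-ps}, Palais--Smale sequences occur only at the levels $j\beta$, and at such a level they satisfy $\dist(\mu(u_\nu),\mathcal M_j)\to0$.

\smallskip
\noindent\emph{Step 1: deformations.} Let $j\ge1$. The compact polyhedron $\mathcal M_j$ is a retract of some neighbourhood $\mathcal N_j=\{\dist(\cdot,\mathcal M_j)<4s_j\}$. So $\xi_j$ extends to $\mathcal N_j$. Let $O_j=X_j\cap\mu^{-1}(\mathcal N_j)$. We claim that there are $\epsilon_j>0$ and a deformation $\Psi^j_t$ of $X_j$ such that
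\begin{itemize}
\item $\Psi^j_t$ does not increase $I$, and $\Psi^j_1(X_j)\subset X_{j-1}\cup O_j$;
\item $\Psi^j_t$ fixes every $u$ with $I(u)\le j\beta+\epsilon_j$ and $\dist(\mu(u),\mathcal M_j)<s_j$.
\end{itemize}

Let $S=\{u:\dist(\mu(u),\mathcal M_j)\ge2s_j\}$. The map $\mu$ is uniformly continuous on sets where $\|u_+\|_q$ is bounded. Hence, for small $\delta$, the $2\delta$-neighbourhood of $S$ lies in $\{\dist(\mu,\mathcal M_j)\ge s_j\}$, and the $\delta$-neighbourhood of $X\setminus S$ lies in $\mu^{-1}(\mathcal N_j)$. On the first of these sets $\|I'\|$ is bounded below at levels near $j\beta$.

For small $\epsilon_j$, the deformation lemma \cite[Lemma 2.3]{Wi} therefore pushes $S\cap\{I\le j\beta+\epsilon_j\}$ below the level $j\beta$. It moves points by at most $\delta$, and is the identity outside the $2\delta$-neighbourhood of $S$. We precede it by the pseudo-gradient retraction of $X_j$ onto $\{I\le j\beta+\epsilon_j\}$, which exists because there are no Palais--Smale sequences at the levels in between. This proves the claim.

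\smallskip
\noindent\emph{Step 2: classes on the sublevel sets.} The path component of $0$ in $X_0$ does not meet $X_{-1}$, since otherwise there would be a mountain pass level in $(0,\beta)$. Its indicator function defines $\theta_0\in H^0(X_0,X_{-1})$. By excision, $H^*(X_{j-1}\cup O_j,X_{j-1})$ is a module over $H^*(O_j)$. Using the coboundary of $(X_j,X_{j-1},X_{j-2})$, define
$$
\theta_j=(\Psi_1^j)^*\Big(\mu^*\xi_j\smile(\partial\theta_{j-1})\big|_{X_{j-1}\cup O_j}\Big)\in H^{j(n+1)}(X_j,X_{j-1}).
$$

\smallskip
\noindent\emph{Step 3: for each $k$, $f_\lambda^*\theta_k=\vartheta_k$ when $\lambda$ is small.} Let $1\le j\le k$. By Proposition \ref{p-up}(a), $I\circ f_\lambda\le j\beta+o(1)$ on $Y_j$.

Moreover $I\circ f_\lambda<(j-1)\beta$ on $D_j$. Indeed, let $t_1=T$. If some other $t_i\ge T_0$, apply (a) with $J=\{1,i\}$. Otherwise $\Omega_1$ contains $B_{c\lambda}(x_1)$, so $H(T)m_1\le-c$, and we take $J=\{1\}$. Thus $f_\lambda$ maps the triple \eqref{triple} to $(X_j,X_{j-1},X_{j-2})$.

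Consider the compact set $\Lambda_j=\{\bx\in Y_j:I(f_\lambda(\bx))\ge j\beta\}\subset P_j$. On it (a) forces $t_i\to1$ and $m_i\to\sigma$ for all $i$. Hence $\mu\circ f_\lambda-\varpi\to0$ uniformly on $\Lambda_j$. For small $\lambda$ this has two consequences.

First, $\Psi^j_t$ fixes $f_\lambda(\Lambda_j)$. So $\Psi_t^j\circ f_\lambda$ is a homotopy of maps
$$
(Y_j,Y_j\setminus\Lambda_j)\to(X_{j-1}\cup O_j,X_{j-1}).
$$
Second, on a neighbourhood of $\Lambda_j$ the maps $\mu\circ f_\lambda$ and $\varpi$ are linearly homotopic in $\mathcal N_j$. Excising to that neighbourhood, we obtain
$$
f_\lambda^*\theta_j=\varpi^*\xi_j\smile\partial f_\lambda^*\theta_{j-1}.
$$
The assertion follows by induction on $j$.

\smallskip
\noindent\emph{Step 4: conclusion.} Let $k$ be large and $\lambda_k=k^{-1-2/a}$. Then $k\sup_{\lambda\le\lambda_k}\eta(\lambda)\to0$. By Proposition \ref{p-up}(a) and (b), the $f_\lambda$ with $0<\lambda\le\lambda_k$ are homotopic maps
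$$
(Y_k,Y_{k-1}\cup D_k)\to(X_k,X_{k-1}).
$$
So $f_{\lambda_k}^*\theta_k=\vartheta_k$. On the other hand $\eta(\lambda_k)\le C\lambda_k^a\log k=o(k^{a/n}\lambda_k^a)$. Parts (b) and (c) then give $f_{\lambda_k}(Y_k)\subset X_{k-1}$. Hence $\vartheta_k=0$, which contradicts Lemma \ref{l-top}. \qed

\section{Multiplicity with large energy excess}\label{s5}

\begin{proposition}\label{p-neck}
Assume that $\eta(\lambda)=o(\lambda)$. Assume also that there is a nonempty open set $B\subset M$ such that, for every $\rho\le\rho_0$,
\begin{equation}\label{rep}
\lambda^{-a_1}\inf_{x\in B}e(x,\lambda)\to+\infty\qquad\text{as }\lambda\to0 .
\end{equation}
Then \eqref{eq} has infinitely many positive solutions with distinct energies.
\end{proposition}

\subsection{Proof of Proposition \ref{p-neck}}
Let $k$ be a large power of $2$, and put $\eta_k=k\sup_{\lambda\le1/k}\eta(\lambda)$, so that $\eta_k\to0$. We shall find a Palais--Smale sequence at a level in $(k\beta,k\beta+\eta_k]$.

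\smallskip
\noindent\emph{Step 1: chains of bubbles.} Take a smooth triangulation of $M$. Let $\pi:M\to\RR^{n-1}$ be affine on each simplex, with the images of the vertices in general position. A fibre of $\pi$ meets each $n$-simplex in at most a segment. So there is $L_0$, independent of $k$, such that among any $k$ points of a fibre two are at distance at most $L_0/k$.

Let $\mathcal P$ be the manifold of pairs $(\lambda,\bx)$, where $0<\lambda<1/k$ and $\bx\in P_k$ has distinct points $x_i$. Its dimension is $1+k(n+1)$. For every $\epsilon>0$, the set
$$
\Lambda_\epsilon=\big\{(\lambda,\bx)\in\mathcal P:\ \pi(x_1)=\dots=\pi(x_k),\ \ I(f_\lambda(\bx))\ge k\beta+\epsilon\big\}
$$
is compact. Indeed, Proposition \ref{p-up}(a) excludes $\lambda\to0$. Part (b) excludes $t_i\to0$, $t_i\to T$ and collisions. By the choice of $L_0$, it also excludes $\lambda\to1/k$. Moreover $I\circ f_\lambda\le k\beta+\eta_k$ on $\mathcal P$.

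\smallskip
\noindent\emph{Step 2: a family of configurations in $B$.} Let $\mathcal K_0$ be a point, representing the set $\{0\}\subset\RR^n$. Define recursively
$$
\mathcal K_{j+1}=(S^{n-1}\times\mathcal K_j\times\mathcal K_j)\big/\big((\theta,\bz',\bz'')\sim(-\theta,\bz'',\bz')\big),
$$
and let a point of $\mathcal K_{j+1}$ represent the set $\bz=(\theta+\frac14\bz')\cup(-\theta+\frac14\bz'')$. Then $\mathcal K_j$ is a closed manifold of dimension $(n-1)(2^j-1)$. Each $\bz\in\mathcal K_j$ consists of $2^j$ distinct points of $B_{4/3}(0)$, with barycentre $0$.

Inside $B$ and inside an open $n$-simplex, choose a chart covering $B_2(0)$ in which $\pi$ is, up to an affine change of $\RR^{n-1}$, the projection along $e_n$. For $k=2^j$ we regard $\mathcal K=\mathcal K_j$ as a family of $k$-point subsets of $B$. The tuple $(\pi(z))_{z\in\bz}$, taken modulo constant tuples, is a section $\Pi(\bz)$ of a vector bundle of rank $(n-1)(k-1)$ over $\mathcal K$.

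This section has exactly one zero $\bz_*$, and it is nondegenerate. Indeed, after a linear isomorphism $\Pi(\bz)$ becomes $(\pi(\theta),\Pi(\bz'),\Pi(\bz''))$. By induction its zeros are $(\pm e_n,\bz'_*,\bz'_*)$. They are nondegenerate, and they are identified in the quotient.

\smallskip
\noindent\emph{Step 3: the barrier.} Choose $\rho\le\rho_0$ so that the points of every $\bz\in\mathcal K$ are at least $3\rho$ apart. Below, $W_{z,\mu}$ is built with this $\rho$, whereas $f_\lambda$ is still built with $\rho_0$. Fix an orthonormal frame over the chart.

For $u\in X$, $\bz\in\mathcal K$ and scales $\mu=(\mu_z)_{z\in\bz}$ in $(0,\delta_0)$, put
$$
\phi=u-\sum_zW_{z,\mu_z},\qquad D=\sum_z\mu_z+\|\phi\| .
$$
Let $\Theta\in(\RR^{n+2})^{\bz}$ collect the integrals in \eqref{orth}. If $\Theta=0$ and $D$ is small, then Proposition \ref{p-low} and \eqref{rep} give
$$
I(u)\ge k\beta+\max_z\mu_z^{a_1}+c\|\phi\|^{\max\{2,p\}} .
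$$
Hence for every small $\delta>0$ there is $\epsilon>0$ such that
\begin{equation}\label{wall}
\Theta=0\ \text{ and }\ D=\delta\quad\Longrightarrow\quad I(u)\ge k\beta+\epsilon .
\end{equation}

\smallskip
\noindent\emph{Step 4: every deformation meets the barrier.} Let $\Gamma$ be the set of continuous maps $\Psi:[0,1]\times X\to X$ with $\Psi_0=\mathrm{id}$ and $I\circ\Psi_\tau\le I$ for all $\tau$. Fix $\Psi\in\Gamma$. On the manifold of all $(\lambda,\bx,\bz,\mu)$, with $(\lambda,\bx)\in\mathcal P$, consider
$$
S_\tau=\big(\Pi(\bx),\ \Theta,\ D-\delta\big),\qquad\text{evaluated at }u=\Psi_\tau(f_\lambda(\bx)).
$$
Here $\Pi(\bx)$ is the tuple $(\pi(x_i))_i$ modulo constants. This is a continuous section of a vector bundle of rank $(n-1)(k-1)+k(n+2)+1$, which equals the dimension of the base.

The zeros of the $S_\tau$, $0\le\tau\le1$, stay in a compact set. Indeed, by \eqref{wall} they satisfy $(\lambda,\bx)\in\Lambda_\epsilon$, so $u$ stays in a compact subset of $X$. We have $\mu_z\le\delta<\delta_0$. If some $\mu_z$ tended to $0$, compactness would give $\liminf\|\phi\|\ge\|\nabla U\|_p$, which is impossible for small $\delta$. Thus the mod $2$ intersection number of $S_\tau$ with the zero section is defined and independent of $\tau$. We show that it equals $1$ for $\tau=0$, if $\delta$ is small.

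Take zeros of $S_0$ with $\delta\to0$. Then $\mu_z\to0$ and $f_\lambda(\bx)-\sum W_{z,\mu_z}\to0$ in $X$. So $f_\lambda(\bx)$ concentrates at the $k$ separated points of $\bz$. This forces $\lambda\to0$, and each $z$ is approached by exactly one point $x_z$ of $\bx$. Write
$$
x_z=\exp_z(\lambda y_z),\qquad\mu_z=\lambda s_z .
$$
Comparing the two bubbles near $z$ gives $(t_z,y_z,s_z)\to(1,0,1)$. Then $\Pi(\bx)=0$ gives $\bz\to\bz_*$.

Use $\lambda$ and $w=(\bz,(t_z,y_z,s_z)_z)$ as coordinates, with $w$ in a small closed ball $\mathcal V$ around $w_*=(\bz_*,(1,0,1)_z)$. By Lemma \ref{l-W}(i), the functions $F=(\Pi(\bx),\Theta)$ and $D$ extend continuously to $\lambda=0$, and $D(0,w_*)=0$. The components of $F(0,w)$ are $\Pi(\bz)$ and the integrals of
$$
t_zs_z^\gamma U(s_zy-y_z)-U(y)
$$
against $U^{q-1},\zeta_0,\dots,\zeta_n$. The derivatives of this function at $(1,0,1)$ are $U$, $-Z_1,\dots,-Z_n$ and $Z_0$. By Step 2 and the choice of the $\zeta_j$, the point $w_*$ is a nondegenerate zero of $F(0,\cdot)$. Take $\mathcal V$ so small that it is the only zero.

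Next choose $\lambda'>0$ such that $F\ne0$ on $[0,\lambda']\times\partial\mathcal V$. Finally choose $\delta<\min D(\lambda',\cdot)$ so small that all zeros of $S_0$ lie inside $[0,\lambda']\times\mathcal V$. The homotopy
$$
\big(F(\theta\lambda,w),\ D(\lambda,w)-\delta\big),\qquad0\le\theta\le1,
$$
has no zero on the boundary of this cylinder. Neither has the linear homotopy from its value at $\theta=0$ to $(F(0,w),\lambda-\lambda'/2)$. The last map has a single, nondegenerate zero. Hence the intersection number is $1$, and $S_1$ has a zero for every $\Psi\in\Gamma$.

\smallskip
\noindent\emph{Step 5: the min-max levels.} By Step 4 and \eqref{wall},
$$
k\beta+\epsilon\ \le\ \mathfrak c_k:=\inf_{\Psi\in\Gamma}\ \max_{\Lambda_\epsilon}I\big(\Psi_1(f_\lambda(\bx))\big)\ \le\ k\beta+\eta_k .
$$
Since $\Gamma$ is closed under composition, the deformation lemma gives a Palais--Smale sequence at the level $\mathfrak c_k$. By Lemma \ref{l-ps} there is a critical point $u_k$ with
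$$
I(u_k)\equiv\mathfrak c_k-k\beta\pmod\beta .
$$
The numbers $\mathfrak c_k-k\beta$ are positive and tend to $0$. Hence $u_k\ne0$ for large $k$, and $I(u_k)$ takes infinitely many values. \qed

\subsection{Proof of Theorem \ref{t2}}
In case (i) we have $a\ge p$. Coercivity gives $\int h=E(1)>0$, so $h\ge c>0$ on some open set $B$. The integral $\int W^p$ is of order $\lambda^p$ if $a>p$, and of order $\lambda^p|\log\lambda|$ if $a=p$. In both cases $\int hW^p=(h(x)+o(1))\int W^p$. By Lemma \ref{l-W}(iv), condition \eqref{rep} holds and $\eta=O(\lambda^p|\log\lambda|)$.

In case (ii) we have $a\ge2$. By Lemma \ref{l-W}(iii), condition \eqref{rep} holds on an open set where $\Scal\le-c<0$, and $\eta=O(\lambda^2|\log\lambda|)$.

In both cases Proposition \ref{p-neck} applies. \qed

\subsection{Proof of Theorem \ref{t1}}
Necessity was shown in the introduction, so let $E$ be coercive.

Let $p<2$. If $a\ge p$, Theorem \ref{t2} applies. If $a<p$, then $\int W^p=O(\lambda^a)$. By Lemma \ref{l-W}(iv) we have $\eta=O(\lambda^a|\log\lambda|)$, and Proposition \ref{p-bc} applies.

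Let $p>2$. If all the coefficients $c_\alpha$ vanish identically, in particular if $A$ is empty, Proposition \ref{p-bc} applies again. Otherwise let $\alpha\in[2,a)$ be the least exponent with $c_\alpha\not\equiv0$. Then $e=c_\alpha(x)\lambda^\alpha+o(\lambda^\alpha)$, uniformly in $x$.

If $c_\alpha$ is positive somewhere, then \eqref{rep} holds near that point and $\eta=O(\lambda^2)$. So Proposition \ref{p-neck} gives infinitely many solutions.

If $c_\alpha(x)<0$ at some point, then \eqref{neh} gives $\max_tI(tW_{x,\lambda})<\beta$ for small $\lambda$. The mountain pass level of $I$ then lies in $(0,\beta)$, and Lemma \ref{l-ps} yields a nonzero critical point. \qed

\appendix
\section{Compactness under positive scalar curvature}\label{app}

Here $p>2$, $a>2$ and $\Scal>0$. We use Harnack's inequality \cite{Tr}, the $C^{1,\alpha}$ estimates \cite{To}, and the following two results.
\begin{itemize}
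\item Every bounded positive solution of \eqref{eq0} is a bubble \cite{Zh,HSW}.
\item If $G$ is $p$-harmonic in a punctured ball and $0\le G\le Cr^{-a}$, then for some $c\ge0$ the function $G-cr^{-a}$ is bounded near $0$, and $\Delta_pG=\Delta_p(cr^{-a})$ as distributions \cite{KV}.
\end{itemize}
Let $u=u_\nu$ be a sequence of positive solutions of \eqref{eq}. We omit the index $\nu$ and pass to subsequences freely. Fix $s_0>0$ such that $4s_0$ is less than the injectivity radius.

\begin{lemma}\label{l-iso}
Let $x=x_\nu$ be a critical point of $u$, let $0<s=s_\nu\le s_0$ and let $d=d(x,\cdot)$. Assume that $d^\gamma u\le C$ on $B_{4s}(x)$ and that $s^\gamma\sup_{B_s(x)}u\to\infty$. Then $s\to0$, and there are numbers $m=o(s^{-\gamma})$ such that
$$
m^{-1}u(\exp_xsy)\to G=r^{-a}+w\qquad\text{in }C^1_{\rm loc}(B_3\setminus\{0\}).
$$
Here $G$ is $p$-harmonic, $w$ is bounded near $0$, and $\liminf_{y\to0}w\le0$.
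\end{lemma}

\begin{proof}
Rescale $u$ by its maximum on $B_{4s}(x)$. The maximum point stays at bounded rescaled distance from $x$. The limit is a bubble, and it is centred at $x$ because $\nabla u(x)=0$. So, defining $\lambda$ by $u(x)=U_\lambda(0)$, we have $\hat u\to U$ in $C^1_{\rm loc}$ and $s/\lambda\to\infty$.

Let $\tau\le s$ be the largest radius such that $\min_{\partial B_t(x)}u\le2U_\lambda(t)$ for all $t\le\tau$. Then $\tau/\lambda\to\infty$. Since $d^pu^{q-p}\le C$, the Harnack and gradient estimates on annuli give
\begin{equation}\label{dom}
u+(\lambda+d)|\nabla u|\le CU_\lambda(d)\qquad\text{on }B_{3\tau}(x).
\end{equation}

Let $\mathsf X=\nabla(d^2/2)$ and
$$
\mathsf T=|\nabla u|^{p-2}du\otimes du-\Big(\frac{|\nabla u|^p}p-\frac{u^q}q\Big)g,\qquad\mathsf Y=\mathsf T(\mathsf X)+\gamma u|\nabla u|^{p-2}\nabla u .
$$
Pohozaev's identity, which holds for $C^1$ solutions \cite{DMS}, reads
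$$
\diver\mathsf Y=\langle\mathsf T,\nabla\mathsf X-g\rangle+hu^{p-1}\big(\langle\mathsf X,\nabla u\rangle+\gamma u\big).
$$
The tensor $\nabla\mathsf X-g$ is $O(d^2)$ and annihilates the radial direction. Its trace is $-\frac13\mathrm{Ric}(\mathsf X,\mathsf X)+O(d^3)$. Since $a>2$ and $p>2$, the bound \eqref{dom} and dominated convergence give
\begin{equation}\label{poh}
\int_{\partial B_\tau(x)}\langle\mathsf Y,\nabla d\rangle=\Big(\frac\kappa{3n}\Scal(x)+o(1)\Big)\lambda^2\ge c\lambda^2,
\end{equation}
with $\kappa$ as in \eqref{kap}. By \eqref{dom} the left-hand side is $O((\lambda/\tau)^a)$. Hence $\tau\to0$.

Put $m=U_\lambda(\tau)=o(\tau^{-\gamma})$. Then $m^{-1}u(\exp_x\tau y)$ converges to a $p$-harmonic function $G$ with $0\le G\le Cr^{-a}$. Integrate \eqref{eq} over $B_\tau(x)$. By \eqref{dom},
$$
\int_{B_\tau(x)}u^{q-1}-hu^{p-1}=(1+o(1))\int_{\RR^n}U_\lambda^{q-1},
$$
so $G$ has the same flux as $r^{-a}$. Thus $w=G-r^{-a}$ is bounded near $0$. From \eqref{poh} we also get
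$$
\mathsf P(G):=\int_{\partial B_1}|\nabla G|^{p-2}G_r(G_r+\gamma G)-\frac1p|\nabla G|^p\ \ge0 .
$$

The function $w$ solves a linear equation in divergence form. On rescaled annuli this equation is uniformly elliptic with H\"older coefficients, because $\nabla r^{-a}\ne0$. So, along a sequence $t\to0$, the functions $w(t\,\cdot)$ converge in $C^1_{\rm loc}(\RR^n\setminus\{0\})$ to a bounded solution of the $p$-Laplace equation linearized at $r^{-a}$. By separation of variables this solution is a constant $w_0$. The Pohozaev flux of $G$ is independent of the radius, and $\mathsf P(r^{-a})=0$. Therefore
$$
\mathsf P(G)=t^{-a}\,\mathsf P\big(r^{-a}+t^aw(t\,\cdot)\big)\longrightarrow-\gamma a^{p-1}|S^{n-1}|\,w_0 .
$$
Hence $w_0\le0$.

If $\tau<s$ along the sequence, then $\min_{\partial B_1}G=2$. Comparison with $(1-\delta)r^{-a}+1$, for $\delta\to0$, gives $w\ge1$ in $B_1\setminus\{0\}$. This is a contradiction, so $\tau=s$.
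\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Coercivity bounds $\max u$ from below. By the Harnack and $C^{1,\alpha}$ estimates, it suffices to bound it from above. Suppose that $\max u\to\infty$.

Let $x_1$ be a maximum point of $u$. Given $x_1,\dots,x_i$, let $x_{i+1}$ maximize $u$ among the critical points $x$ with $d(x,x_j)^\gamma u(x)\ge1$ for all $j\le i$, as long as there are any. This produces a finite set $F$. We have $d(x_i,x_j)^\gamma u(x_i)\ge1$ for $i\ne j$, and $\dist(x,F)^\gamma u(x)<1$ at every critical point $x$. It follows that
$$
\dist(\cdot,F)^\gamma u\le C\quad\text{on }M .
$$
Indeed, otherwise we rescale at a maximum point of the left-hand side and obtain a bubble. Its strict maximum produces a critical point of $u$ at which the left-hand side is large.

Let $8s$ be the smaller of $8s_0$ and the least distance between two points of $F$. If $s\not\to0$, Lemma \ref{l-iso} at $x_1$ gives a contradiction. So $s\to0$, and $8s=d(x,x')$ for some $x,x'\in F$. Put $\tilde u(y)=s^\gamma u(\exp_xsy)$. The rescaled sets $F$ converge to a discrete set $F_\infty\subset\RR^n$, which contains $0$ and at least one other point. Off $F_\infty$ the functions $\tilde u$ are locally bounded. At the rescaled points of $F$ they are locally bounded away from zero.

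If $\tilde u$ were locally bounded on $\RR^n$, its limit would be a bubble with two critical points. So it blows up at some point of $F_\infty$. By Lemma \ref{l-iso} and Harnack's inequality, $\tilde u\to0$ locally uniformly off $F_\infty$. Another application of Harnack's inequality shows that $\tilde u$ blows up at every point of $F_\infty$.

Normalize $\tilde u$ as in Lemma \ref{l-iso} at $x$. The limit $G$ is positive and $p$-harmonic on $\RR^n\setminus F_\infty$. By the lemma and Harnack's inequality, it tends to $+\infty$ at each point of $F_\infty$. Comparison with $(1-\delta)(r^{-a}-R^{-a})$ on large balls $B_R$ gives $w=G-r^{-a}\ge0$. Because of the second pole, $w\not\equiv0$. As $w$ solves a locally uniformly elliptic linear equation, it is positive on $\RR^n\setminus F_\infty$. A last comparison gives $w\ge\min_{\partial B_1}w>0$ in $B_1\setminus\{0\}$. This contradicts Lemma \ref{l-iso}. \qed

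\end{document}
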